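\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\op}{\mathrm{op}}
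\newcommand{\ME}{\textup{\textsf{ME}}}
\newcommand{\ZFC}{\textup{\textsf{ZFC}}}
\newcommand{\seq}[2]{\langle#1\colon #2\in\omega\rangle}
\DeclareMathOperator{\ba}{ba}
\DeclareMathOperator{\fin}{Fin}

\begin{document}

\title[The Grothendieck and Nikodym properties]{The Grothendieck property of Boolean algebras consistently implies the Nikodym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sobota and \.Zuchowski proved that the Grothendieck property implies the Nikodym property for Boolean algebras generated by ideals in $\sigma$-complete algebras. We show that the implication holds for all Boolean algebras, provided that Lebesgue measure can be extended to any countable family of sets. By a theorem of Carlson this assumption is consistent with \ZFC. In view of Talagrand's example under the Continuum Hypothesis, the existence of a Boolean algebra with the Grothendieck property but without the Nikodym property is therefore independent of \ZFC.

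Concerning the converse implication, we construct in \ZFC\ a family of $\frakc$ many pairwise non-isomorphic $\F_\sigma$ subalgebras of $\wp(\omega)$ with the Nikodym property but without the Grothendieck property. This lowers the class $\F_{\sigma\delta}$ obtained by Sobota and \.Zuchowski to the optimal one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\aA$ be a Boolean algebra and let $\ba(\aA)$ be the space of bounded finitely additive real measures on $\aA$, with the variation norm. A sequence $\seq{\mu_n}{n}$ in $\ba(\aA)$ is \textit{pointwise null} if $\mu_n(A)\to0$ for all $A\in\aA$. This paper compares the following two classical properties.

\begin{definition}
$\aA$ has the \textit{Nikodym property} if all pointwise null sequences in $\ba(\aA)$ are norm bounded.
\end{definition}

\begin{definition}
$\aA$ has the \textit{Grothendieck property} if all norm bounded pointwise null sequences in $\ba(\aA)$ are weakly null.
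\end{definition}

Every $\sigma$-complete algebra has both properties (\cite{And61}, \cite{Gro53}). Schachermayer \cite{Sch82} showed that the algebra of Jordan measurable subsets of $[0,1]$ has only the first one. An algebra with only the second one was obtained by Talagrand \cite{Tal84} under the Continuum Hypothesis. Sobota and Zdomskyy \cite{SZma} weakened his assumption to $\mathfrak p=\frakc$, and G\l odkowski and Widz \cite{GW} forced an example of size $\omega_1<\frakc$. Whether an example exists in \ZFC\ has remained open; see \cite[Question 1.4]{GW} and the introduction to \cite{SZ}.

Sobota and \.Zuchowski \cite{SZ} ruled out a large class of candidates. They proved that if $\iI$ is an ideal in a $\sigma$-complete algebra and the subalgebra $\iI\cup\iI^*$ generated by $\iI$ fails the Nikodym property, then it fails the Grothendieck property. More generally, they reached this conclusion whenever the failure of the Nikodym property is witnessed by a sequence with a so-called strong Nikodym concentration point. Our main result removes every restriction on the algebra and on the witnessing sequence. By Talagrand's theorem this requires an additional axiom, and we use the following one.

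\begin{definition}
The \textit{measure extension axiom} \ME\ states that for every countable family of subsets of the Cantor space, the standard product measure extends to a $\sigma$-additive measure on a $\sigma$-field containing this family.
\end{definition}

Carlson \cite{Car84} proved that if \ZFC\ is consistent, then so is $\ZFC+\ME$. The axiom holds, for instance, after adding $\omega_2$ random reals to a model of the Continuum Hypothesis; see also \cite[\S552]{Fre}.

\begin{theorem}\label{thm:main}
Assume \ME. Then every Boolean algebra with the Grothendieck property has the Nikodym property.
\end{theorem}

Together with the theorems of Carlson and Talagrand, this settles the problem above. No large cardinals are involved.

\begin{corollary}
If \ZFC\ is consistent, then the existence of a Boolean algebra with the Grothendieck property but without the Nikodym property is independent of \ZFC.
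\end{corollary}

Recall that a Banach space is \textit{Grothendieck} if weak* convergent sequences in its dual converge weakly. An algebra $\aA$ has the Grothendieck property exactly when the space $C(St(\aA))$ of continuous functions on its Stone space is Grothendieck. The continuous simple functions form a dense subalgebra of this space, so Theorem \ref{thm:main} is a special case of the next result.

\begin{theorem}\label{thm:dense}
Assume \ME. Let $K$ be a compact space such that $C(K)$ is Grothendieck, and let $\fB$ be a dense subalgebra of $C(K)$. Then $\fB$ is barrelled, that is, every sequence of Radon measures on $K$ which is bounded at each $f\in\fB$ is norm bounded.
\end{theorem}

The proof has three ingredients. Suppose that an unbounded sequence of measures is pointwise bounded on $\fB$. First, using Dvoretzky's theorem, we find a measure $\lambda$ such that functions in $L_1(\lambda;\R^n)$ can be converted into measures built from this sequence (Proposition \ref{prop:transfer}). Second, the Grothendieck property provides, for each choice of signs, an element of $\fB$ correlated with those signs. The axiom \ME\ lets us treat this element as a random function, and this is its only use. Third, from the product of two independent such random functions we extract vector functions with very small supports. They are almost orthogonal to every bounded vector function which annihilates the product with high probability (Proposition \ref{prop:key}). Converting them into measures gives a disjointly supported weak* null sequence which is not norm null, a contradiction. Random signs were used before by Sobota and Zdomskyy \cite{SZreal}, to show that adding a random real destroys both properties of infinite ground model algebras.

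\medskip

The other main theorem of \cite{SZ} concerns the converse implication. It provides $\frakc$ many pairwise non-isomorphic $\F_{\sigma\delta}$ subalgebras of $\wp(\omega)$ with the Nikodym property but without the Grothendieck property. We obtain, in \ZFC, the optimal form of this result.

\begin{theorem}\label{thm:fsigma}
There are $\frakc$ many pairwise non-isomorphic $\F_\sigma$ subalgebras of $\wp(\omega)$, each generated by an ideal, which have the Nikodym property but not the Grothendieck property. No $\mathbb G_\delta$ subalgebra of $\wp(\omega)$ has this combination of properties.
\end{theorem}

Section \ref{sec:prelim} fixes notation and lists the classical tools. Sections \ref{sec:euclid} and \ref{sec:random} contain the analytic part of the proof of Theorem \ref{thm:dense}, which is completed in Section \ref{sec:proof}. Theorem \ref{thm:fsigma} is proved in Section \ref{sec:fsigma}, independently of Sections \ref{sec:euclid}--\ref{sec:proof}. We close with two questions.

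\section{Preliminaries}\label{sec:prelim}

All scalars are real and compact spaces are Hausdorff. By $M(K)=C(K)^*$ we denote the space of Radon measures on a compact space $K$. For $\nu\in M(K)$, $|\nu|$ is its variation, and $\nu(g)=\int g\,d\nu$ for bounded Borel $g$, scalar or $\R^n$-valued. If $\theta\in M(K)$ is a probability, we identify $L_1(\theta)$ with the space of measures absolutely continuous with respect to $\theta$.

For $c,c'\in\R^n$, $|c|$ is the Euclidean norm and $c\cdot c'$ is the scalar product. If $(X,P)$ is a probability space, then $\E$ is the expectation, and measurability on $X\times K$ refers to the product with the Borel $\sigma$-field. For a function $h$ on $X\times K$ we write $h_x=h(x,\cdot)$.

We use the following classical theorems (see \cite{AK}).
\begin{itemize}
\item (Bessaga--Pe\l czy\'nski) A normalized weakly null sequence has a basic subsequence.
\item (Dunford--Pettis) A bounded subset of $L_1(\theta)$ is relatively weakly compact if and only if it is uniformly integrable.
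\item (Dvoretzky) For all $n$ and $\gamma>0$ there is $N$ such that for every norm $q$ on $\R^N$ there are an $n$-dimensional subspace $V$ and $a>0$ with $a|c|\le q(c)\le(1+\gamma)a|c|$ for $c\in V$.
\end{itemize}
The last statement follows from the usual form of Dvoretzky's theorem, since a $(2n-1)$-dimensional ellipsoid has a spherical central section of dimension $n$.

For a subalgebra $\fB$ of $C(K)$ put $\fB_1=\{f\in\fB\colon\|f\|_\infty\le1\}$.

\begin{lemma}\label{lem:groth}
Let $C(K)$ be Grothendieck, let $\fB$ be a dense subalgebra, and let $\seq{\sigma_n}{n}$ be a norm bounded sequence in $M(K)$.
\begin{enumerate}[(a)]
\item If $\sigma_n(f)$ converges (to $0$) for each $f\in\fB$, then the sequence converges weakly (to $0$).
\item If the $\sigma_n$ are concentrated on pairwise disjoint Borel sets and $\inf_n\|\sigma_n\|>0$, then $\limsup_n\sigma_n(f)>0$ for some $f\in\fB_1$.
\end{enumerate}
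\end{lemma}
\begin{proof}
In (a) the sequence is weak* convergent, by the density of $\fB$. In (b) there is a bounded Borel function $g$ with $\sigma_n(g)=\|\sigma_n\|$ for all $n$, so the sequence is not weakly null. Apply (a) and multiply the resulting function by a suitable scalar.
\end{proof}

\section{Euclidean modifications of anti-Nikodym sequences}\label{sec:euclid}

In this section and in Section \ref{sec:proof} we fix a counterexample to the conclusion of Theorem \ref{thm:dense}. Thus $C(K)$ is Grothendieck, $\fB$ is a dense subalgebra, and $\seq{\mu_m}{m}$ is a sequence in $M(K)$ with $\sup_m\|\mu_m\|=\infty$ such that
\[p(g)=\sup_m|\mu_m(g)|\]
is finite for $g\in\fB$. We use $p(g)\in[0,\infty]$ for all bounded Borel functions $g$. Fix a probability $\theta\in M(K)$ such that all $\mu_m$ lie in $L_1(\theta)$. The axiom \ME\ is not needed in this section.

\begin{lemma}\label{lem:W}
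There are infinite-dimensional linear subspaces $W_0\supseteq W_1\supseteq\dots$ of $L_1(\theta)$ such that the unit ball of $W_0$ is uniformly integrable and
\begin{equation}\label{eq:W}
|\nu(g)|\le2^{-j}\|\nu\|\,p(g)
\end{equation}
for all $j$, all $\nu\in W_j$, and all bounded Borel $g$ with $p(g)<\infty$.
\end{lemma}
\begin{proof}
Pass to a subsequence with $0<\|\mu_m\|\to\infty$. By Lemma \ref{lem:groth}, the measures $\nu_m=\mu_m/\|\mu_m\|$ form a weakly null sequence. After passing to further subsequences, there is $b>0$ such that $|a_m|\le b\|\sum_la_l\nu_l\|$ for all finite linear combinations, and $\|\mu_m\|\ge2^{m+1}b$ for all $m$. Then the linear spans $W_j$ of $\{\nu_m\colon m\ge j\}$ satisfy \eqref{eq:W}.

Any sequence in the unit ball of $W_0$ has a subsequence along which each coefficient converges. Since $\sum_m|\nu_m(f)|<\infty$ for $f\in\fB$, this subsequence converges pointwise on $\fB$, and hence weakly. By the Eberlein--\v Smulian theorem the ball is relatively weakly compact, and so it is uniformly integrable.
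\end{proof}

\begin{lemma}\label{lem:euclid}
There is a non-atomic probability $\lambda\in L_1(\theta)$ with the following property. For every finite Borel partition $\pP$ of $K$, $n\ge1$, and $\gamma>0$, there is a linear map $T\colon\R^n\to W_0$ such that for all $c\in\R^n$:
\begin{enumerate}[(i)]
\item $\|Tc\|\le2|c|$, and $|(Tc)(g)|\le\gamma|c|\,p(g)$ whenever $p(g)<\infty$;
\item $\sum_{Q\in\pP}\big||Tc|(Q)-\lambda(Q)|c|\big|\le\gamma|c|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a pair $\alpha=(\pP,n)$. Take a subspace of $W_n$ of large finite dimension, with some Euclidean structure. Apply Dvoretzky's theorem successively to the norms
\[\nu\mapsto|\nu|(Q)+\gamma'\|\nu\|,\qquad Q\in\pP,\]
with accuracy $\gamma'$. This gives an $n$-dimensional subspace on which each of these norms, and so also their sum $(1+\gamma'|\pP|)\|\cdot\|$, is within the factor $1+\gamma'$ of a multiple of the Euclidean norm. Taking $\gamma'$ small and rescaling, we obtain a linear map $T_\alpha\colon\R^n\to W_n$ such that $\lambda_\alpha=|T_\alpha e_1|$ is a probability and
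\[\sum_{Q\in\pP}\big||T_\alpha c|(Q)-\lambda_\alpha(Q)|c|\big|\le|c|/n\qquad(c\in\R^n).\]
In particular, $\|T_\alpha c\|\le2|c|$.

Direct the pairs $\alpha$ by refinement of $\pP$ and by the size of $n$. The net $(\lambda_\alpha)$ is uniformly integrable, so it has a weak cluster point $\lambda\in L_1(\theta)$, which is a probability. Given $\pP$, $n$, and $\gamma$, choose $\alpha=(\pP',n')$ beyond $(\pP,n)$ with $1/n'\le\gamma/2$ and $\sum_{Q\in\pP}|\lambda_\alpha(Q)-\lambda(Q)|\le\gamma/2$. The restriction of $T_\alpha$ to $\R^n$ satisfies (ii), and it satisfies (i) by \eqref{eq:W}.

Finally, suppose that $\lambda(\{z\})>0$ for some $z\in K$. Choose $\alpha_j=(\pP_j,n_j)$ with $n_j\to\infty$ and $\lambda_{\alpha_j}(\{z\})\ge\lambda(\{z\})/2$. By \eqref{eq:W} and Lemma \ref{lem:groth}, the measures $T_{\alpha_j}e_1$ tend weakly to $0$. Hence $\lambda_{\alpha_j}(\{z\})=|(T_{\alpha_j}e_1)(\{z\})|\to0$, a contradiction. A Radon measure vanishing on points is non-atomic.
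\end{proof}

We fix this $\lambda$ and write $\|\tau\|_1=\lambda(|\tau|)$ for $\tau\colon K\to\R^n$. The next proposition converts vector functions into measures.

\begin{proposition}\label{prop:transfer}
Let $(X,P)$ be a probability space, $h\colon X\times K\to[-1,1]$ a measurable function, $\tau\colon K\to\R^n$ a bounded Borel function, and $\gamma>0$. Then there is $\sigma\in M(K)$, concentrated on $\{\tau\ne0\}$ and satisfying $\big|\|\sigma\|-\|\tau\|_1\big|\le\gamma$, with the following property. For each $f\in\fB_1$ there is a Borel function $\psi\colon K\to\R^n$ with $|\psi|\le1$ such that
\[|\sigma(f)-\lambda(\psi\cdot\tau)|\le\gamma\]
and, for every $b>0$,
\[\E\big[1_{\{x\colon p(fh_x)\le b\}}\,|\lambda(\psi h_x)|\big]\le\gamma(1+b).\]
\end{proposition}
\begin{proof}
Put $\eta=\gamma/(4n+2)$. Choose a finite Borel partition $\pP$, a function $\tau'\colon K\to\R^n$, and a measurable function $h'\colon X\times K\to[-1,1]$ such that:
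\begin{itemize}
\item $\tau'$ and all $h'_x$ are constant on each piece of $\pP$;
\item $|\tau-\tau'|\le\eta$ everywhere;
\item $\E\int|h_x-h'_x|\,d|\nu|\le\eta$ for $\nu=\lambda$ and for all $\nu$ in the unit ball of $W_0$.
\end{itemize}
By uniform integrability, the last condition holds once $h'$ is close enough to $h$ in $L_1(P\times\theta)$. So $h'$ can be taken to be a finite combination of indicators of measurable rectangles.

Take $\gamma'>0$ with $\gamma'|\pP|(1+\sup|\tau'|)\le\gamma/2$, and let $T$ be given by Lemma \ref{lem:euclid} for $\pP$, $n$, and $\gamma'$. Put $R_i=Te_i$ and define
\[d\sigma=\sum_i\tau_i\,dR_i,\qquad d\sigma'=\sum_i\tau'_i\,dR_i.\]
Then $\|\sigma-\sigma'\|\le2n\eta$. If $c_Q$ is the value of $\tau'$ on $Q\in\pP$, then $\|\sigma'\|=\sum_Q|Tc_Q|(Q)$, which is within $\gamma/2$ of $\|\tau'\|_1$ by (ii). This proves the estimate for $\|\sigma\|$.

Let $f\in\fB_1$ and put $v_Q=(R_i(f1_Q))_{i\le n}$. For every $c\in\R^n$ we have
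\[v_Q\cdot c\le|Tc|(Q)\le(\lambda(Q)+\gamma')|c|.\]
Hence there is $\psi_Q\in\R^n$ with $|\psi_Q|\le1$ and $|v_Q-\lambda(Q)\psi_Q|\le\gamma'$. Let $\psi$ equal $\psi_Q$ on $Q$. As $\sigma'(f)=\sum_Qv_Q\cdot c_Q$, we get $|\sigma'(f)-\lambda(\psi\cdot\tau')|\le\gamma/2$, and the first inequality follows.

In the same way, $|\lambda(\psi h'_x)-(R_i(fh'_x))_{i\le n}|\le\gamma/2$ for every $x$. Thus
\[|\lambda(\psi h_x)|\le\int|h_x-h'_x|\,d\Big(\lambda+\sum_i|R_i|\Big)+\frac\gamma2+\big|(R_i(fh_x))_{i\le n}\big|.\]
The expectation of the first term is at most $(2n+1)\eta=\gamma/2$. By (i), the last term is at most $\gamma b$ whenever $p(fh_x)\le b$.
\end{proof}

\section{Products of two random functions}\label{sec:random}

In this section $(K,\lambda)$ may be any probability space. All functions are assumed to be measurable.

\begin{definition}
A \textit{configuration of order $n$} consists of pairwise disjoint measurable sets $Y_1,\dots,Y_n\sub K$ with $\lambda(Y_i)\le1/n$ and, for $l=1,2$, of:
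\begin{itemize}
\item a probability space $(X_l,P_l)$;
\item a function $h^l\colon X_l\times K\to[-1,1]$;
\item independent random variables $s^l_1,\dots,s^l_n$ on $X_l$, uniformly distributed on $\{-1,1\}$.
\end{itemize}
On $(X,P)=(X_1\times X_2,P_1\times P_2)$ we then put, for $x=(t,u)$,
\[h_x=h^1_th^2_u,\qquad s_i(x)=s^1_i(t)s^2_i(u),\qquad D(x)=\sum_{i=1}^ns_i(x)\lambda(1_{Y_i}h_x).\]
\end{definition}

Given a configuration and a bounded function $\varphi\colon K\to\R^n$, define
\[Z\varphi(x)=\sum_{i=1}^ns_i(x)\lambda(\varphi_ih_x),\qquad
\|\varphi\|_\op=\sup_{|c|=1}\|c\cdot\varphi\|_{L_2(\lambda)}=\sup_{\|g\|_{L_2(\lambda)}\le1}|\lambda(\varphi g)|.\]
For $G\sub\{1,\dots,n\}$, $i\ne j$, and $y,z\in K$, let
\[q_{ij}(y,z)=\E\big[s_is_jh_x(y)h_x(z)\big],\qquad d^G_i(y)=\sum_{j\in G\sm\{i\}}\int|q_{ij}(y,z)|\,d\lambda(z).\]
We write $d_i$ for $d_i^{\{1,\dots,n\}}$. The first part of the following lemma is the reason for using two factors.

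\begin{lemma}\label{lem:moment}
We have $\sum_id_i(y)\le2$ for every $y\in K$. If $\varphi_i=0$ for $i\notin G$, then
\begin{equation}\label{eq:moment}
\E(Z\varphi)^2\le\|\varphi\|_\op^2+\sum_{i\in G}\lambda(\varphi_i^2d_i^G).
\end{equation}
\end{lemma}
\begin{proof}
By independence, $q_{ij}=q^1_{ij}q^2_{ij}$, where $q^l_{ij}(y,z)=\int s^l_is^l_jh^l_t(y)h^l_t(z)\,dP_l(t)$. The functions $s^l_is^l_j$, $i<j$, are orthonormal, so Bessel's inequality gives $\sum_{i\ne j}q^l_{ij}(y,z)^2\le2$. By the Cauchy--Schwarz inequality, $\sum_{i\ne j}|q_{ij}(y,z)|\le2$. Integrating over $z$ proves the first claim.

Expanding the square, we get
\[\E(Z\varphi)^2=\E|\lambda(\varphi h_x)|^2+\sum_{i\ne j}\iint\varphi_i(y)\varphi_j(z)q_{ij}(y,z)\,d\lambda(y)\,d\lambda(z).\]
The first term is at most $\|\varphi\|_\op^2$. To bound the second one, use the inequality $2|\varphi_i(y)\varphi_j(z)|\le\varphi_i(y)^2+\varphi_j(z)^2$ and the symmetry $q_{ij}(y,z)=q_{ji}(z,y)$.
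\end{proof}

In the next proposition it is essential that $\beta$ does not depend on $\zeta$, and that $\tau$ is chosen before the event $F$.

\begin{proposition}\label{prop:key}
Let $0<\eps<1$ and $\beta=(\eps^2/20)^6$. For every $0<\zeta<1$ there are $L\ge1$ and $n_0$ with the following property. For every configuration of order $n\ge n_0$ and every event $H\sub\{D\ge\eps\}$ with $P(H)\ge\eps$, there are an event $C\sub H$ with $P(C)\ge\beta$ and a function $\tau\colon K\to\R^n$ such that:
\begin{enumerate}
\item $\|\tau\|_1=1$, $|\tau|\le L$, and $\lambda(\{\tau\ne0\})\le\zeta$;
\item for every $\psi\colon K\to\R^n$ with $|\psi|\le1$ and every event $F\sub X$,
\[|\lambda(\psi\cdot\tau)|\le2P(F\mid C)^{1/3}+\zeta+L\sqrt n\;\E\big[1_{X\sm F}|\lambda(\psi h_x)|\big].\]
\end{enumerate}
\end{proposition}
\begin{proof}
Fix an integer $\ell\ge100/(\beta\zeta)^2$ and $0<\delta_0\le1/\ell$ with $30\delta_0^{1/2}\le\zeta$. Put $\delta_{r+1}=\delta_r^6$ and $L=1/(\beta\delta_\ell)$. Below, ``$n$ is large'' refers to conditions involving only $\eps,\zeta,\delta_0,\dots,\delta_\ell$. These conditions determine $n_0$.

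\medskip
\noindent\textit{Step 1: choice of a scale and of a set of coordinates.}
The intervals $(\delta_r^3,\delta_r^{1/2}]$, $r<\ell$, are pairwise disjoint, and $\sum_i\lambda(d_i)\le2$. So for some $\delta=\delta_r$ the sets $M_i=\{\delta^3<d_i\le\delta^{1/2}\}$ satisfy $\sum_i\lambda(1_{M_i}d_i)\le2/\ell$. Put
\[S_i=\{d_i>\delta^{1/2}\}\cup Y_i,\qquad b_i=\E\big[1_Hs_i\lambda(1_{Y_i}h_x)\big].\]
Then $\sum_i\lambda(S_i)\le3\delta^{-1/2}$, $|b_i|\le1/n$, and $\sum_ib_i=\E[1_HD]\ge\eps^2$.

Let $\Lambda=\{i\colon\lambda(S_i)\le n^{-1/2}\}$. At most $3(n/\delta)^{1/2}$ indices lie outside $\Lambda$, so $\sum_{i\in\Lambda}b_i\ge3\eps^2/4$ for large $n$. We claim that there is $G\sub\Lambda$ such that
\begin{align}
&\sum_{i\in G}\lambda(d_i^G)\le20\delta^2,&&\sum_{i\in G}\lambda(1_{M_i}d_i^G)\le20\delta^2/\ell,\label{eq:G1}\\
&\sum_{i\in G}\lambda(S_i)\le30\delta^{1/2},&&\sum_{i\in G}b_i\ge\delta\eps^2/2.\label{eq:G2}
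\end{align}
Indeed, put each element of $\Lambda$ into $G$ independently with probability $\delta$. The mean of $1_G(i)d_i^G(y)$ is at most $\delta^2d_i(y)$. By Markov's inequality, each of the three upper bounds fails with probability at most $1/10$. The sum $\sum_{i\in G}b_i$ has mean at least $3\delta\eps^2/4$ and variance at most $\delta/n$. So for large $n$ the lower bound also fails with probability at most $1/10$, which proves the claim.

For $\varphi\colon K\to\R^n$ let $\varphi^S$ be the function with coordinates $1_G(i)1_{S_i}\varphi_i$. If $|\varphi|\le1$, then for $g\in L_2(\lambda)$ we have
\[\sum_{i\in G}\lambda(1_{S_i}\varphi_ig)^2\le\sum_{i\in G}\lambda(S_i)\lambda(\varphi_i^2g^2)\le n^{-1/2}\lambda(g^2).\]
Hence, for large $n$,
\begin{equation}\label{eq:op}
\|\varphi^S\|_\op\le n^{-1/4}\le\delta^{3/2}.
\end{equation}

\medskip
\noindent\textit{Step 2: choice of $C$ and $\tau$.}
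For an event $C$ define $\mm(C)\colon K\to\R^n$ by
\[\mm(C)_i(y)=1_G(i)1_{S_i}(y)\,\E\big[1_Cs_ih_x(y)\big].\]
The map $\mm$ is additive, $|\mm(C)|\le1$ by Bessel's inequality, and
\begin{equation}\label{eq:dual}
\lambda(\varphi\cdot\mm(C))=\E\big[1_CZ(\varphi^S)\big].
\end{equation}
Take the supremum over $|\varphi|\le1$. By \eqref{eq:moment}, \eqref{eq:G1}, and \eqref{eq:op}, we obtain
\[\|\mm(C)\|_1\le(\delta^3+20\delta^2)^{1/2}P(C)^{1/2}\le5\delta P(C)^{1/2}.\]
On the other hand, testing with $\varphi_i=1_{Y_i}$ and using \eqref{eq:G2} gives $\|\mm(H)\|_1\ge\delta\eps^2/2$. Therefore
\[\kappa=\sup\big\{\|\mm(C)\|_1/P(C)^{1/3}\colon C\sub H,\ P(C)>0\big\}\]
lies between $\delta\eps^2/2$ and $5\delta$.

Choose $C\sub H$ of positive measure with $\|\mm(C)\|_1\ge\kappa P(C)^{1/3}/2$. Then $\delta\eps^2/4\le5\delta P(C)^{1/6}$, that is, $P(C)\ge\beta$. Consequently,
\begin{equation}\label{eq:lower}
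\|\mm(C)\|_1\ge\delta\eps^2\beta^{1/3}/4=5\delta\beta^{1/2}\ge\delta\beta\ge1/L.
\end{equation}
Moreover, for every event $F$,
\begin{equation}\label{eq:robust}
\|\mm(C\cap F)\|_1\le\kappa P(C\cap F)^{1/3}\le2P(F\mid C)^{1/3}\|\mm(C)\|_1.
\end{equation}
Put $\tau=\mm(C)/\|\mm(C)\|_1$. Condition (1) follows from \eqref{eq:lower} and \eqref{eq:G2}. By \eqref{eq:op} and \eqref{eq:lower}, we also have $\|\tau\|_\op\le Ln^{-1/4}$.

\medskip
\noindent\textit{Step 3: verification of \textup{(2)}.}
We may assume that $\psi_i=0$ for $i\notin G$, since this does not change the left-hand side and does not increase the right-hand side. The positive semidefinite matrix $(\lambda(\psi_i\psi_j))_{i,j\in G}$ has trace at most $1$. Let $v_1,\dots,v_k\in\R^G$ be orthonormal eigenvectors corresponding to all its eigenvalues greater than $\delta^3$. Thus $k\le\delta^{-3}$. Let $\Pi$ be the orthogonal projection of $\R^G$ onto their orthogonal complement, and put $\varphi(y)=\Pi\psi(y)$. Then
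\[|\varphi|\le1,\qquad\|\varphi\|_\op\le\delta^{3/2},\qquad|Z\varphi(x)|\le\sqrt n\,|\lambda(\varphi h_x)|\le\sqrt n\,|\lambda(\psi h_x)|.\]
For large $n$ we also have
\begin{equation}\label{eq:rank}
|\lambda((\psi-\varphi)\cdot\tau)|\le\sum_{a=1}^k\big|\lambda\big((v_a\cdot\psi)(v_a\cdot\tau)\big)\big|\le\delta^{-3}\|\tau\|_\op\le\zeta/2.
\end{equation}

Let $\chi=\varphi-\varphi^S$. By \eqref{eq:op}, $\|\chi\|_\op\le2\delta^{3/2}$. The coordinate $\chi_i$ vanishes on $S_i$, and outside $S_i\cup M_i$ we have $d_i^G\le\delta^3$. Since $|\chi|\le1$, inequalities \eqref{eq:moment} and \eqref{eq:G1} yield
\[\E(Z\chi)^2\le4\delta^3+\delta^3+20\delta^2/\ell\le25\delta^2/\ell\le(\delta\beta\zeta/2)^2.\]
By \eqref{eq:dual},
\[\lambda(\varphi\cdot\mm(C))=\lambda(\varphi\cdot\mm(C\cap F))+\E[1_{C\sm F}Z\varphi]-\E[1_{C\sm F}Z\chi].\]
Dividing by $\|\mm(C)\|_1$ and using \eqref{eq:lower} and \eqref{eq:robust}, we get
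\[|\lambda(\varphi\cdot\tau)|\le2P(F\mid C)^{1/3}+L\sqrt n\;\E\big[1_{X\sm F}|\lambda(\psi h_x)|\big]+\zeta/2.\]
Adding \eqref{eq:rank} finishes the proof.
\end{proof}

\section{The Nikodym property under the measure extension axiom}\label{sec:proof}

We now assume \ME\ and return to the objects $K,\fB,\mu_m,p,\theta,\lambda$ of Section \ref{sec:euclid}.

\subsection{Measurable versions of families of functions}

The space $L_2(\theta)$ need not be separable, so we cannot expect to make an arbitrary family of functions jointly measurable. The following weaker statement will suffice.

\begin{lemma}\label{lem:select}
Let $X_0=\{-1,1\}^\Gamma$, where $\Gamma$ is countably infinite, and let $f_t\colon K\to[-1,1]$, $t\in X_0$, be Borel functions. Then there are a probability $P_0$ on $X_0$ extending the product measure and a measurable function $h\colon X_0\times K\to[-1,1]$ such that:
\begin{enumerate}[(a)]
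\item all $h_t$ are measurable with respect to a single countably generated $\sigma$-field of Borel sets;
\item for each separable set $V\sub L_1(\theta)$ there is a $P_0$-null set outside of which $\nu(f_t)=\nu(h_t)$ for all $\nu\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the closed linear span of the $f_t$ in $L_2(\theta)$ is non-zero. It has an orthonormal basis $\{e_\xi\colon\xi\in\Xi\}$ with $\Xi\sub\R$. For each $t$ choose an expansion
\[f_t=\sum_{i\in\omega}a_i(t)e_{\xi_i(t)}.\]
Apply \ME\ to the preimages of rational intervals under the functions $a_i$ and $\xi_i$. This gives an extension $P_0$ of the product measure for which all these functions are measurable.

For $v\in L_2(\theta)$, the function $\xi\mapsto\theta(e_\xi v)$ has countable support. Hence the function
\[t\mapsto\theta(f_tv)=\sum_ia_i(t)\theta(e_{\xi_i(t)}v)\]
is measurable. The set $\Xi_0=\{\xi\colon P_0(\xi_i=\xi)>0\text{ for some }i\}$ is countable. Choose a refining sequence of finite Borel partitions $\pP_r$ generating a $\sigma$-field $\Sigma$ for which all $e_\xi$, $\xi\in\Xi_0$, are measurable. Put
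\[h_t=\limsup_{r\to\infty}\E_\theta[f_t\mid\pP_r],\]
with the conditional expectations taken to be $0$ on null pieces. Then $h$ is jointly measurable and (a) holds. By martingale convergence, $h_t$ is a version of $\E_\theta[f_t\mid\Sigma]$.

Let $v\in L_2(\theta)$ and $w=v-\E_\theta[v\mid\Sigma]$. The set of those $\xi$ for which $\theta(e_\xi w)\ne0$ is countable and disjoint from $\Xi_0$. So, almost surely, no $\xi_i(t)$ belongs to it. Thus $\theta(f_tw)=0$ almost surely, which means that $\theta(f_tv)=\theta(h_tv)$. To get (b), apply this to a countable subset of $L_2(\theta)$ whose closure in $L_1(\theta)$ contains $V$.
\end{proof}

Let $\seq{n_k}{k}$ be a sequence of positive integers. As $\lambda$ is non-atomic, we can fix a Borel partition $\seq{U_k}{k}$ of $K$ with $\lambda(U_k)=2^{-k-1}$ and split each $U_k$ into Borel sets $Y_{k,1},\dots,Y_{k,n_k}$ of equal measure. Let $\Gamma=\{(k,i)\colon k\in\omega,\ 1\le i\le n_k\}$ and $X_0=\{-1,1\}^\Gamma$. For $t\in X_0$, let $g_t\colon K\to\{-1,1\}$ be equal to $t(k,i)$ on $Y_{k,i}$.

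\begin{proposition}\label{prop:players}
For $l=1,2$ there are a probability $P_l$ extending the product measure on $X_0$ and a measurable function $h^l\colon X_0\times K\to[-1,1]$ with the following properties. Put $P=P_1\times P_2$ and, for $x=(t,u)$,
\[h_x=h^1_th^2_u,\qquad D_k(x)=\lambda(1_{U_k}g_tg_uh_x).\]
\begin{enumerate}[(a)]
\item For every $f\in\fB$ we have $p(fh_x)<\infty$ for $P$-almost all $x$.
\item There are $c>0$, pairwise disjoint finite sets $J_M\sub\omega$ $(M\in\omega)$, and events $H_k\sub\{D_k\ge c\lambda(U_k)\}$ such that, for each $M$, the events $H_k$, $k\in J_M$, are pairwise disjoint and $\sum_{k\in J_M}P(H_k)\ge c$.
\end{enumerate}
\end{proposition}
\begin{proof}
We describe a construction which will be applied twice. Its input is a sequence $\seq{w_k}{k}$ of disjointly supported bounded Borel functions, each vanishing outside finitely many of the sets $U_j$, such that $\inf_k\|w_k\|_1>0$ and $\sup_k\|w_k\|_1\le1$.

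For each $t\in X_0$, Lemma \ref{lem:groth}(b) gives $f_t\in\fB_1$ with $\limsup_k\lambda(w_kg_tf_t)>0$. Let $P_0$ and $h$ be given by Lemma \ref{lem:select} for this family. There are only countably many distinct measures $w_kg_t\,d\lambda$. Hence the random variables $a_k(t)=\lambda(w_kg_th_t)$ satisfy $\limsup_ka_k>0$ almost surely. So there are $c'>0$ and a partition of $\omega$ into finite intervals $I_N$, $N\in\omega$, with
\[P_0(a_k\ge c'\text{ for some }k\in I_N)\ge1/2.\]
For $k\in I_N$ let $E_k$ be the event that $k$ is the least element of $I_N$ with $a_k\ge c'$. The output is the sequence
\[w'_N(y)=\sum_{k\in I_N}w_k(y)\int_{E_k}g_t(y)h_t(y)\,dP_0(t),\qquad N\in\omega.\]
We have $\lambda(w'_N)\ge c'/2$ and $\|w'_N\|_1\le\sum_{k\in I_N}P_0(E_k)\le1$. Thus the output is again an admissible input.

Apply the construction to $w_k=1_{U_k}/\lambda(U_k)$, obtaining $f^1_t,P_1,h^1,I_N,E_k,w'_N$. Then apply it to $\seq{w'_N}{N}$, obtaining $f^2_u,P_2,h^2,I'_M,E'_N,w''_M$. For some $c>0$ and all $M$, Fubini's theorem gives
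\[2c\le\lambda(w''_M)=\sum_{N\in I'_M}\sum_{k\in I_N}\E\big[1_{E_k\times E'_N}D_k/\lambda(U_k)\big].\]
The rectangles in this sum are pairwise disjoint, and $D_k\le\lambda(U_k)$. Hence (b) holds with $J_M=\bigcup_{N\in I'_M}I_N$ and, for $k\in I_N$,
\[H_k=(E_k\times E'_N)\cap\{D_k\ge c\lambda(U_k)\}.\]

For (a), fix $f\in\fB$ and note that $x\mapsto p(fh_x)$ is measurable. By Lemma \ref{lem:select}(a), the measures $fh^1_t\,d\mu_m$, where $t\in X_0$ and $m\in\omega$, form a separable subset of $L_1(\theta)$. So, for $P_2$-almost every $u$,
\[\mu_m(fh^1_th^2_u)=\mu_m(fh^1_tf^2_u)\quad\text{for all $t$ and $m$.}\]
Fix such a $u$ and apply Lemma \ref{lem:select}(b) to the measures $ff^2_u\,d\mu_m$. For $P_1$-almost every $t$, the right-hand side equals $\mu_m(ff^1_tf^2_u)$ for all $m$. Since $ff^1_tf^2_u\in\fB$, these numbers are bounded in $m$. Now (a) follows from Fubini's theorem.
\end{proof}

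\subsection{Proof of Theorem \ref{thm:dense}}

We first choose the parameters. Put $\eps_k=4^{-k-1}$ and $\beta_k=(\eps_k^2/20)^6$. Enumerate lexicographically, by $j\in\omega$, the pairs of integers $(k,r)$ with $k\ge0$ and $1\le r\le1/\beta_k$. Let $k(j)$ be the first coordinate of the $j$-th pair. Recursively put
\[\zeta_j=2^{-j-1}/\max\{1,L_0,\dots,L_{j-1}\},\]
and let $L_j$ and $n_0(j)$ be given by Proposition \ref{prop:key} for $\eps_{k(j)}$ and $\zeta_j$. Apply Proposition \ref{prop:players} with
\[n_k=\max\{n_0(j)\colon k(j)=k\}.\]

For each $k$, the sets $Y_{k,i}$, the functions $h^1,h^2$, and the signs $t(k,i)$ and $u(k,i)$ form a configuration of order $n_k$ with $D=D_k$. Discarding finitely many $M$, we may assume that $c\lambda(U_k)\ge\eps_k$ for all $k\in J_M$ and that $\sum_{k\in J_M}\eps_k\le c/2$.

For $k\in J_M$ apply Proposition \ref{prop:key} to $H_k$, remove the resulting event, and repeat for as long as the remainder has measure at least $\eps_k$. Each step removes measure at least $\beta_k$, so there are at most $1/\beta_k$ steps. In the $r$-th step use $\zeta_j$, where $j$ is the number of the pair $(k,r)$, and denote the outcome by $C_j$ and $\tau_j$. Let $A_M$ be the set of the numbers $j$ used for $k\in J_M$. The sets $A_M$ are finite and pairwise disjoint. For each $M$, the events $C_j$, $j\in A_M$, are pairwise disjoint and
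\begin{equation}\label{eq:mass}
c/2\le\sum_{j\in A_M}P(C_j)\le1.
\end{equation}
From now on, $j$ and $j'$ range over $\bigcup_MA_M$.

Let $\tilde\tau_j$ be $\tau_j$ changed to $0$ on $\bigcup_{j'>j}\{\tau_{j'}\ne0\}$. The functions $\tilde\tau_j$ are disjointly supported and
\[\|\tau_j-\tilde\tau_j\|_1\le L_j\sum_{j'>j}\zeta_{j'}\le2^{-j-1}.\]
Let $\sigma_j$ be given by Proposition \ref{prop:transfer} for $h$, $\tilde\tau_j$, and $\gamma_j=2^{-j-1}/(L_j\sqrt{n_{k(j)}})$. These measures are concentrated on pairwise disjoint Borel sets, and $\big|\|\sigma_j\|-1\big|\le2^{-j}$. Put
\[\rho_M=\sum_{j\in A_M}P(C_j)\sigma_j.\]
The $\rho_M$ are also concentrated on pairwise disjoint Borel sets. By \eqref{eq:mass}, $c/4\le\|\rho_M\|\le2$ for all large $M$.

Fix $f\in\fB_1$ and $\eta>0$. By Proposition \ref{prop:players}(a), there is $b>0$ such that the event $F=\{x\colon p(fh_x)>b\}$ has probability less than $\eta$. For each $j$ take the function $\psi$ given by Proposition \ref{prop:transfer} for $\sigma_j$ and $f$. By Proposition \ref{prop:key}(2),
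\begin{align*}
|\sigma_j(f)|&\le\gamma_j+2^{-j-1}+|\lambda(\psi\cdot\tau_j)|\\
&\le\gamma_j+2^{-j-1}+2P(F\mid C_j)^{1/3}+\zeta_j+L_j\sqrt{n_{k(j)}}\,\gamma_j(1+b)\\
&\le2P(F\mid C_j)^{1/3}+2^{-j-1}(4+b).
\end{align*}
H\"older's inequality and the disjointness of the events $C_j$ give
\[\sum_{j\in A_M}P(C_j)P(F\mid C_j)^{1/3}=\sum_{j\in A_M}P(C_j)^{2/3}P(F\cap C_j)^{1/3}\le\eta^{1/3}.\]
Since $\min A_M\to\infty$, it follows that $\limsup_M|\rho_M(f)|\le2\eta^{1/3}$. As $\eta$ was arbitrary, $\rho_M(f)\to0$ for every $f\in\fB_1$. This contradicts Lemma \ref{lem:groth}(b), and so Theorems \ref{thm:dense} and \ref{thm:main} are proved.\qed

\section{$\F_\sigma$ algebras with the Nikodym property and without the Grothendieck property}\label{sec:fsigma}

In this section we work in \ZFC. For a lower semicontinuous (lsc) submeasure $w$ on a countable set, $\fin(w)=\{B\colon w(B)<\infty\}$ is an $\F_\sigma$ ideal. Recall that lsc submeasures are countably subadditive.

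\subsection{Two boundedness lemmas}

The first lemma is a form of the local-to-global criterion of Drewnowski, Florencio, and Pa\'ul \cite{DFP}; compare the characterization by non-negative measures in \cite[Section 4.2]{SZ}.

\begin{lemma}\label{lem:criterion}
Let $\iI$ be a proper ideal on a set $\Omega$. If every finitely additive function $\rho\colon\iI\to[0,\infty)$ is bounded, then the algebra $\iI\cup\iI^*$ has the Nikodym property.
\end{lemma}
\begin{proof}
Suppose that $\seq{\mu_n}{n}$ is pointwise null and unbounded. For $B\in\iI$ the algebra $\wp(B)$ has the Nikodym property, so $\sup_n|\mu_n|(B)<\infty$. Moreover,
\[\|\mu_n\|\le2\sup_{B\in\iI}|\mu_n|(B)+|\mu_n(\Omega)|.\]
Hence there are $n_k\in\omega$ and $B_k\in\iI$ with $|\mu_{n_k}|(B_k)\ge4^k$. Then $\rho=\sum_k2^{-k}|\mu_{n_k}|$ is finite and unbounded on $\iI$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $w$ be an lsc submeasure on a countable set partitioned into sets $X_n\in\fin(w)$, $n\in\omega$. Assume that $\lim_Nw(B\sm\bigcup_{n<N}X_n)=0$ for all $B\in\fin(w)$. If $\rho\colon\fin(w)\to[0,\infty)$ is finitely additive and $\sum_n\rho(X_n)<\infty$, then $\rho$ is bounded.
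\end{lemma}
\begin{proof}
Otherwise, choose $B_j\in\fin(w)$ with $\rho(B_j)\ge j+\sum_n\rho(X_n)$. Removing finitely many of the $X_n$ from $B_j$, we get $B_j'$ with $w(B'_j)\le2^{-j}$ and $\rho(B'_j)\ge j$. Then $\bigcup_jB'_j$ is in $\fin(w)$, but $\rho$ cannot be finite on it.
\end{proof}

\subsection{The construction}

Let
\[\Omega=\{(n,i,d)\colon n\le i<\omega,\ d\in\{0,1\}^i\}.\]
Let $\pi\colon\Omega\to\omega$ be the finite-to-one map $(n,i,d)\mapsto i$, and let $X_n$ be the set of points with first coordinate $n$. We define two submeasures.

The first one is a covering submeasure in the style of Mazur \cite{Maz}. Recursively choose integers $N_k$ and consecutive intervals $\Delta_k$ partitioning $\omega$ such that, with $\Omega_k=\pi^{-1}[\Delta_k]$,
\[N_k\ge2^k\Big(1+\sum_{l<k}|\Omega_l|\Big),\qquad|\Delta_k|=2^{N_k}-1.\]
Identify $\Delta_k$ with the set of non-zero vectors of $(\mathbb Z/2\mathbb Z)^{N_k}$. For $a\in(\mathbb Z/2\mathbb Z)^{N_k}$ put $H_{k,a}=\{z\in\Delta_k\colon a\cdot z=1\}$. For $A\sub\Delta_k$ let $c_k(A)$ be the least number of sets $H_{k,a}$ needed to cover $A$. Then $c_k(A)\le|A|$. Also $c_k(\Delta_k)=N_k$, because fewer than $N_k$ linear functionals have a common non-trivial zero. Define
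\[\varphi(A)=\sum_kc_k(A\cap\Delta_k)/N_k\qquad(A\sub\omega).\]

For the second submeasure, given $B\sub\Omega$ and $n\le i$, let $B(n,i)=2^{-i}|\{d\colon(n,i,d)\in B\}|$. Put
\[v(B)=\sup\Big\{\sum_{l\le r}B(n_l,i_l)\colon r\in\omega,\ n_0\le i_0<n_1\le i_1<\dots<n_r\le i_r\Big\}.\]
Both $\varphi$ and $v$ are lsc submeasures, and $v(X_n)=1$. If $v(B)<\infty$, then
\begin{equation}\label{eq:tail}
\lim_{N\to\infty}v\Big(B\sm\bigcup_{n<N}X_n\Big)=0.
\end{equation}
Indeed, take a chain of pairs $(n_l,i_l)$ whose sum almost attains $v(B)$. It can be continued by any chain which starts beyond its last index, so all such chains have small sums.

Finally, let
\[\jJ=\{B\sub\Omega\colon\varphi(\pi[B])<\infty\},\qquad\iI=\{B\cup B'\colon B\in\fin(v),\ B'\in\jJ\}.\]
The ideal $\iI$ is a continuous image of a $\sigma$-compact set, so it is $\F_\sigma$.

\begin{proposition}\label{prop:bounded}
Every finitely additive function $\rho\colon\iI\to[0,\infty)$ is bounded.
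\end{proposition}
\begin{proof}
Put $\rho_0(A)=\rho(\pi^{-1}[A])$ for $A\in\fin(\varphi)$. Each point of $\Delta_k$ lies in half of the sets $H_{k,a}$, so $\rho_0(H_{k,a_k})\ge\rho_0(\Delta_k)/2$ for some $a_k$. The set $\bigcup_kH_{k,a_k}$ belongs to $\fin(\varphi)$, and hence $\sum_k\rho_0(\Delta_k)<\infty$. By Lemma \ref{lem:tail}, $\rho_0$ is bounded. Thus $\rho$ is bounded on $\jJ$.

It follows that $\rho_1(B)=\sup_{B'\in\jJ}\rho(B\cap B')$ is bounded and additive on $\iI$. The function $\rho_2=\rho-\rho_1$ is non-negative and additive. It vanishes on $\jJ$, and in particular on finite sets. It remains to show that $\rho_2$ is bounded on $\fin(v)$. By \eqref{eq:tail} and Lemma \ref{lem:tail}, we only need to check that $\sum_n\rho_2(X_n)<\infty$.

Suppose not, and choose $m_0<m_1<\dots$ such that $\sum_{m_j\le n<m_{j+1}}\rho_2(X_n)\ge2^j$. The set
\[\{(n,i,d)\in\Omega\colon m_j\le n<m_{j+1}\le i\}\]
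is cofinite in the union of these sets $X_n$. Split it into $2^j$ parts according to the first $j$ digits of $d$. One part $T_j$ has $\rho_2(T_j)\ge1$. All intervals $[n,i]$ occurring in $T_j$ contain $m_{j+1}$, so $v(T_j)\le2^{-j}$. The sets $T_j$ are pairwise disjoint and their union is in $\fin(v)$. This contradicts the finiteness of $\rho_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fsigma}]
For an infinite set $M\sub\omega$ let $\Omega^M=\bigcup_{k\in M}\Omega_k$ and $\iI_M=\iI\cap\wp(\Omega^M)$. Let $\aA_M$ be the subalgebra of $\wp(\Omega^M)$ generated by $\iI_M$. Identifying $\Omega^M$ with $\omega$, we may regard $\aA_M$ as an $\F_\sigma$ subalgebra of $\wp(\omega)$.

As $\varphi(\pi[\Omega^M])=\infty$, there is a free ultrafilter $\mathcal U$ on $\omega$ which contains $\pi[\Omega^M]$ and is disjoint from $\fin(\varphi)$. For $B\sub\Omega^M$ put
\[\nu_n(B)=\lim_{i\to\mathcal U}B(n,i).\]
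Then $\nu_n$ is a finitely additive probability concentrated on $X_n\cap\Omega^M\in\iI_M$, and it vanishes on sets from $\jJ$. If $\limsup_n\nu_n(B)>\eps>0$, then we can choose $n_0\le i_0<n_1\le i_1<\dots$ with $B(n_l,i_l)>\eps$ for all $l$, so $v(B)=\infty$. Hence $\nu_n(B)\to0$ for all $B\in\iI_M$. In particular, $\Omega^M\notin\iI_M$.

The measures $\nu_{2n}-\nu_{2n+1}$ form a pointwise null sequence on $\aA_M$. They have norm $2$ and are concentrated on pairwise disjoint elements of $\aA_M$, so the sequence is not weakly null. Thus $\aA_M$ does not have the Grothendieck property. It has the Nikodym property by Lemma \ref{lem:criterion} and Proposition \ref{prop:bounded}, since any additive $\rho$ on $\iI_M$ extends to $\iI$ by $B\mapsto\rho(B\cap\Omega^M)$.

Next we show that $\aA_M$ and $\aA_{M'}$ are not isomorphic if $M\cap M'$ is finite. The counting argument is similar to that in \cite[Section 6.3]{SZ}. The atoms of both algebras are the singletons, so an isomorphism is induced by a bijection $g\colon\Omega^M\to\Omega^{M'}$. Since $\aA_M$ lacks the Grothendieck property, it is not all of $\wp(\Omega^M)$, and therefore $\iI_M=\{B\colon\wp(B)\sub\aA_M\}$. The same holds for $M'$, so $g$ maps $\iI_M$ onto $\iI_{M'}$.

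Let $B^-$, respectively $B^+$, be the set of points which $g$ moves from some $\Omega_k$ to an $\Omega_l$ with $l<k$, respectively $l>k$. These two sets cover all but finitely many points of $\Omega^M$. For every $k$, both $B^-\cap\Omega_k$ and $g[B^+]\cap\Omega_k$ have at most $\sum_{l<k}|\Omega_l|\le2^{-k}N_k$ elements. Hence $B^-$ and $g[B^+]$ belong to $\jJ$. It follows that $B^-,B^+\in\iI_M$, and so $\Omega^M\in\iI_M$, a contradiction. An almost disjoint family of $\frakc$ many sets $M$ now gives the required algebras.

Finally, a $\mathbb G_\delta$ subalgebra of $\wp(\omega)$ is a $\mathbb G_\delta$ subgroup of the compact group $(\wp(\omega),\triangle)$, so it is closed. A closed subalgebra is closed under countable unions. It is therefore $\sigma$-complete and has the Grothendieck property.
\end{proof}

\section{Open questions}

Theorem \ref{thm:main} fails under $\mathfrak p=\frakc$ by \cite{SZma}. It is natural to ask whether its hypothesis can also be expressed by cardinal characteristics. Let $\mathcal N$ denote the Lebesgue null ideal.

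\begin{question}
Does $\operatorname{non}(\mathcal N)<\operatorname{cov}(\mathcal N)$ imply that every Boolean algebra with the Grothendieck property has the Nikodym property?
\end{question}

We used \ME\ only to obtain measurability in Lemma \ref{lem:select}. This suggests that the axiom may be unnecessary for definable algebras.

\begin{question}
Is it provable in \ZFC\ that every analytic subalgebra of $\wp(\omega)$ with the Grothendieck property has the Nikodym property?
\end{question}

\begin{thebibliography}{99}

\bibitem{AK} F. Albiac, N. J. Kalton, \textit{Topics in Banach Space Theory}, Graduate Texts in Mathematics 233, Springer, 2006.

\bibitem{And61} T. And\^o, \textit{Convergent sequences of finitely additive measures}, Pacific J. Math. 11 (1961), 395--404.

\bibitem{Car84} T. J. Carlson, \textit{Extending Lebesgue measure by infinitely many sets}, Pacific J. Math. 115 (1984), 33--45.

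\bibitem{DFP} L. Drewnowski, M. Florencio, P. J. Pa\'ul, \textit{Some new classes of rings of sets with the Nikodym property}, in: Functional Analysis (Trier, 1994), de Gruyter, 1996, 143--152.

\bibitem{Fre} D. H. Fremlin, \textit{Measure Theory}, Vol. 5: \textit{Set-theoretic Measure Theory}, Torres Fremlin.

\bibitem{GW} D. G\l odkowski, A. Widz, \textit{Epic math battle of history: Grothendieck vs Nikodym}, arXiv:2401.13145.

\bibitem{Gro53} A. Grothendieck, \textit{Sur les applications lin\'eaires faiblement compactes d'espaces du type $C(K)$}, Canad. J. Math. 5 (1953), 129--173.

\bibitem{Maz} K. Mazur, \textit{$F_\sigma$-ideals and $\omega_1\omega_1^*$-gaps in the Boolean algebras $P(\omega)/I$}, Fund. Math. 138 (1991), 103--111.

\bibitem{Sch82} W. Schachermayer, \textit{On some classical measure-theoretic theorems for non-sigma-complete Boolean algebras}, Dissertationes Math. 214 (1982).

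\bibitem{SZma} D. Sobota, L. Zdomskyy, \textit{Construction under Martin's axiom of a Boolean algebra with the Grothendieck property but without the Nikodym property}, arXiv:2312.16155.

\bibitem{SZreal} D. Sobota, L. Zdomskyy, \textit{Convergence of measures after adding a real}, Arch. Math. Logic 63 (2024), 135--162.

\bibitem{SZ} D. Sobota, T. \.Zuchowski, \textit{The Nikodym and Grothendieck properties of Boolean algebras and rings related to ideals}, arXiv:2510.19744.

\bibitem{Tal84} M. Talagrand, \textit{Propri\'et\'e de Nikodym et propri\'et\'e de Grothendieck}, Studia Math. 78 (1984), 165--171.

\end{thebibliography}

\end{document}
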